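\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{On the Existence of Infinite Minimal Surfaces\\ in a Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider surfaces $\varphi:\Z^d\to\R^n$ whose energy is the sum of a Dirichlet term and a random potential with short-range correlations. A surface is minimal if no finite modification lowers its energy. Dembin, Elboim, Hadas and Peled conjectured that minimal surfaces on $\Z^d$ exist for all $d\geq 2$ and $n\geq1$. For $d\geq5$ they arise as limits with flat boundary conditions, but for $d\leq4$ such boundary conditions produce delocalized surfaces. We prove the conjecture for the smoothed white noise potential, at every disorder strength, and show that there are continuum many minimal surfaces. They can be taken asymptotically linear if $d\geq3$ or $n=1$, and asymptotic to harmonic quadratic polynomials in the remaining cases. The proof averages the law of the environment seen from a finite surface over a family of boundary conditions, and uses entropy to show that the average stays uniformly integrable.
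\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and the main result}

Fix a dimension $d\geq2$ and a codimension $n\geq1$. Let $W=(W_v)_{v\in\Z^d}$ be independent white noises on $\R^n$, with joint law $\Pp$. Let $b:\R^n\to\R$ be a Lipschitz function supported in the unit ball, and put
\[
\eta_v(y)=\int b(x-y)\,W_v(dx)\ ,\qquad v\in\Z^d,\ y\in\R^n\ .
\]
The strength of the disorder is absorbed in $b$ and is arbitrary. Almost surely each $\eta_v$ is continuous and $\eta_v(y)=o(|y|)$. For a finite set $\Lambda\subset\Z^d$, the energy of a {\it surface} $\varphi:\Z^d\to\R^n$ in $\Lambda$ is
\begin{equation}\label{eq:H}
H_\Lambda(\varphi)=\frac12\sum_{\substack{\{u,v\}:\ u\sim v\\ \{u,v\}\cap\Lambda\neq\emptyset}}|\varphi_u-\varphi_v|^2+\sum_{v\in\Lambda}\eta_v(\varphi_v)\ .
\end{equation}
This is the harmonic model of minimal surfaces in a random environment \cite{DEHP}, also known as the disordered elastic manifold. We call $\varphi$ {\it minimal in $\Lambda$} if it minimizes $H_\Lambda$ among the surfaces that agree with it outside $\Lambda$. The set of infinite minimal surfaces, or ground states, is
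\[
\G(W)=\{\varphi:\ \varphi\text{ is minimal in every finite }\Lambda\subset\Z^d\}\ .
\]
Heights are unbounded, so compactness does not show that $\G(W)$ is non-empty. Dembin, Elboim, Hadas and Peled conjectured that it is non-empty whenever $d\geq2$ \cite[Section~7]{DEHP}. Our main result confirms this.

\begin{thm}\label{thm:main}
For all $d\geq2$ and $n\geq1$, the set $\G(W)$ almost surely has the cardinality of the continuum.
\end{thm}

The proof also gives the shape of the surfaces at infinity. Let $\Pol$ be the following space of discrete harmonic maps $h:\Z^d\to\R^n$, homogeneous of degree $m$.
\begin{itemize}
\item If $d\geq3$, then $m=1$ and $\Pol$ is the space of linear maps.
\item If $d=2$, then $m=2$ and $\Pol=\{v\mapsto (v_1^2-v_2^2)\,a+2v_1v_2\,a':\ a,a'\in\R^n\}$.
\end{itemize}
Write $q$ for the dimension of $\Pol$ and $\dim_H$ for Hausdorff dimension. Set $\xi_0=\max\{1-d/4,0\}$.

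\begin{thm}\label{thm:hit}
Let $\zeta>\xi_0$, and let $K\subset\Pol$ be compact with $\dim_HK>q-2n/3$. Almost surely there are $h\in K$ and $\varphi\in\G(W)$ such that
\begin{equation}\label{eq:asym}
|\varphi_v-h(v)|=O(|v|^\zeta)\qquad\text{as }|v|\to\infty\ .
\end{equation}
\end{thm}

For an interface in three-dimensional space, linear growth is possible as well.

\begin{thm}\label{thm:plane}
Let $d=2$, $n=1$ and $\zeta>1/2$. Let $K$ be a compact set of linear maps $\R^2\to\R$ with $\dim_HK>1$. Almost surely there are $h\in K$ and $\varphi\in\G(W)$ satisfying \eqref{eq:asym}.
\end{thm}

We do not know whether surfaces of linear growth exist when $d=2$ and $n\geq2$. The proof of Theorem~\ref{thm:hit} needs $2\xi_0<m$, and $d=2$, $m=1$ is exactly the borderline.

\subsection{Previous results}

The closest work is \cite{DEHP}. It shows that the minimizer in a large box with zero boundary values is localized for $d\geq5$ and delocalized for $d\leq4$, and it bounds the roughness exponent above by $\xi_0$. For $d\geq5$, localization yields elements of $\G(W)$ as subsequential limits. This route is not available for $d=2,3,4$, and to our knowledge existence was open in these dimensions for every $n$. Strongly correlated potentials are treated in \cite{DEP}.

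Related questions have a long history. For $d=1$, infinite minimal surfaces are the analogue of bigeodesics in first-passage percolation \cite{Newman}, whose absence in the plane is the subject of the recent preprint \cite{OAI}. For $n=1$ they are the analogue of non-constant ground states of the disordered ferromagnet. There the number of ground states is two or infinity \cite{Wehr}, and non-constant ones exist on $\Z^D$ for $D\geq4$ and concentrated couplings \cite{BGP}. The latter result again comes from localization. We use an exact symmetry of \eqref{eq:H} that the ferromagnet lacks, and we make no claim about that model.

Our approach has points in common with the work of Arguin and Damron \cite{AD} on the Edwards-Anderson spin glass. They point out that boundary conditions chosen independently of the disorder may miss ground states. They therefore work with the whole set of ground states, which inherits every symmetry of the disorder. They average over this set and over translations, and compare independent samples from the resulting measure. In \cite{AD} this restricts the number of ground states. Here an average over boundary conditions produces ground states.

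The set $\G(W)$ is covariant under translations and also under the addition of any harmonic function. We start with a minimal surface in a large box and let $Q$ be the law of the environment seen from a uniformly chosen point on it. Under $Q$ a minimal surface passes near the origin, but $Q$ may become singular with respect to $\Pp$ as the box grows. Adding $h\in\Pol$ gives another law $Q^h$ with the same two features. We prove that the {\it average} of $Q^h$ over $h$ does not become singular. The reason is that, at scale $r$, the density of $Q^h$ is essentially at most $r^{n\zeta}$ and depends only on the noise within distance $r^\zeta$ of the graph of $h$. For independent samples of $h$ these neighborhoods barely overlap, and a law of large numbers applies.

Several ingredients are borrowed. The roughness estimate of Section~\ref{sec:rough} is a variant of the bounds of \cite{DEHP} and rests on their shift identity. Shearer's inequality \cite{CGFS} is used, as in Galicza and Pete \cite{GP}, to show that a sparse random set of coordinates carries little information. Averaging positive martingales over a parameter is familiar from Kahane's theory \cite{Kahane}. Theorem~\ref{thm:plane} is a rough-surface counterpart of the theorem of Marstrand and Falconer \cite{Marstrand,Falconer} that a subset of $\R^3$ containing a translate of every plane has positive measure.

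Section~\ref{sec:elem} contains the symmetries of $\G(W)$ and the roughness estimate. Section~\ref{sec:seen} studies the law $Q$. The three theorems are proved in Section~\ref{sec:main}.

\section{Elementary properties of the set of minimal surfaces}\label{sec:elem}

We write $\Lambda_r=[-r,r]^d\cap\Z^d$, and $\F_r$ for the $\sigma$-algebra generated by $(W_v)_{v\in\Lambda_r}$. All $\sigma$-algebras are completed. The scales $r$, $R$ and $L$ are powers of two. Integer parts of vectors are taken coordinatewise. The constants $C,c>0$ may change from line to line and may depend on the model, the exponents and $K$, but never on $r$, $R$ or $L$. In proving the theorems we are free to decrease $\zeta$, so we assume $\xi_0<\zeta<1$.

\subsection{Covariance and compactness}

For $u\in\Z^d$ and $s:\Z^d\to\R^n$, define
\[
(\tau_uW)_v=W_{u+v}\ ,\qquad (T_sW)_v=W_v(s_v+\cdot)\ .
\]
The potential associated with $T_sW$ is $\eta_v(s_v+\cdot)$. Both maps preserve $\Pp$. A vector $y\in\R^n$ is identified with the constant function.

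\begin{lem}\label{lem:cov}
Let $s$ be discrete harmonic. Then $\varphi$ is minimal in $\Lambda$ for $W$ if and only if $\varphi-s$ is minimal in $\Lambda$ for $T_sW$.
\end{lem}

\begin{proof}
The potential terms of the two energies coincide. By summation by parts, the difference of the Dirichlet terms depends only on the values of $\varphi$ outside $\Lambda$.
\end{proof}

Let $K$ be a compact subset of $\Pol$ or of the space of linear maps, and let $M>0$. Define $E_r=E_r(K,M)$ as the event that there are $h\in K$ and a surface $\chi$, minimal in $\Lambda_r$, with
\begin{equation}\label{eq:Er}
|\chi_v-h(v)|\leq M(1+|v|)^\zeta\qquad\text{for all }v\in\Lambda_{r+1}\ .
\end{equation}
These events decrease in $r$. Each is the projection of a Borel set and depends only on the noise in $\Lambda_r$, so $E_r\in\F_r$.

\begin{lem}\label{lem:zeroone}
If $\inf_r\Pp(E_r)>0$, then almost surely there are $h\in K$ and $\varphi\in\G(W)$ satisfying \eqref{eq:asym}.
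\end{lem}

\begin{proof}
On $\bigcap_rE_r$, the pairs $(h,\chi)$ in \eqref{eq:Er} converge pointwise along a subsequence. The limiting surface is in $\G(W)$ because each $H_\Lambda$ is continuous. So the desired event has positive probability. By Lemma~\ref{lem:cov} it is invariant under the constant shifts $T_y$, and white noise is ergodic under these shifts.
\end{proof}

\subsection{Roughness in finite volume}\label{sec:rough}

Let $\varphi=\varphi(W)$ be the minimizer of $H_{\Lambda_{4L}}$ among surfaces vanishing outside $\Lambda_{4L}$. Minimizers form a non-empty compact set, and in case of a tie we take the lexicographically first. For finitely supported functions, write $\langle f,g\rangle=\sum_{\{u,v\}:u\sim v}(f_u-f_v)\cdot(g_u-g_v)$ and $\|f\|_\nabla^2=\langle f,f\rangle$. The norm of $L^p(\Pp)$ is $\|\cdot\|_p$.

\begin{lem}\label{lem:linear}
If $s:\Z^d\to\R^n$ is deterministic and supported in $\Delta\subseteq\Lambda_{4L}$, then for $1\leq p<\infty$,
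\[
\|\langle\varphi,s\rangle\|_p\leq C_p\,|\Delta|^{1/4}\,\|s\|_\nabla\ .
\]
\end{lem}

\begin{proof}
Let $\mathcal E(W)$ be the minimal energy. Using $\varphi-s$ as a competitor in the environment $T_sW$ gives
\begin{equation}\label{eq:shift}
\langle\varphi,s\rangle\leq \mathcal E(W)-\mathcal E(T_sW)+\tfrac12\|s\|_\nabla^2\ .
\end{equation}
Condition on $(W_v)_{v\notin\Delta}$. Then $\mathcal E(W)$ is the infimum of a Gaussian process whose variances are at most $C|\Delta|$. By Gaussian concentration \cite[Chapter~7]{Ledoux}, it differs from its conditional median by at most $C_p|\Delta|^{1/2}$ in $L^p$. The variable $\mathcal E(T_sW)$ has the same conditional law. Applying \eqref{eq:shift} to $\pm ts$ for $t>0$, we get
\[
\|\langle\varphi,s\rangle\|_p\leq C_p|\Delta|^{1/2}/t+t\|s\|_\nabla^2\ .
\]
Now optimize over $t$.
\end{proof}

\begin{prop}\label{prop:rough}
Let $\xi>\xi_0$ and $1\leq p<\infty$. For all $u,w\in\Lambda_{2L}$,
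\[
\|\varphi_u\|_p\leq CL^\xi\qquad\text{and}\qquad\|\varphi_u-\varphi_w\|_p\leq C|u-w|^\xi\ .
\]
\end{prop}

\begin{proof}
We treat one coordinate of $\varphi$ at a time. Let $\Pi_D$ be the orthogonal projection, for $\langle\cdot,\cdot\rangle$, on the functions supported in $D$. Suppose that
\[
u+\Lambda_r\subseteq D\subseteq D'\subseteq(u+\Lambda_{8r})\cap\Lambda_{4L}\ .
\]
Then $\Pi_{D'}-\Pi_D$ is the orthogonal projection on the space $\mathcal V$ of functions supported in $D'$ and harmonic in $D$.

We use the mean value inequality: a function $f$ harmonic in $u+\Lambda_r$ satisfies $|f_u|^2\leq Cr^{-d}\sum_{v\in u+\Lambda_r}|f_v|^2$ (see \cite{Delmotte}). Apply it to $f\in\mathcal V$, together with the Poincar\'e inequality, and also to the discrete derivatives of $f$. This gives
\[
|f_u|\leq Cr^{1-d/2}\|f\|_\nabla\ ,\qquad |f_w-f_u|\leq C|w-u|\,r^{-d/2}\|f\|_\nabla\quad\text{for }w\in u+\Lambda_{r/2}\ .
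\]
A linear functional on $\mathcal V$ has the form $\langle\cdot,s\rangle$ with $s\in\mathcal V$, and its norm is $\|s\|_\nabla$. Hence Lemma~\ref{lem:linear} shows that $f=(\Pi_{D'}-\Pi_D)\varphi$ satisfies
\begin{equation}\label{eq:onescale}
\|f_u\|_p\leq Cr^{1-d/4}\ ,\qquad\|f_w-f_u\|_p\leq C|w-u|\,r^{-d/4}\quad\text{for }w\in u+\Lambda_{r/2}\ .
\end{equation}
In the same way $\|(\Pi_{u+\Lambda_1}\varphi)_u\|_p\leq C$. Summing the first bound in \eqref{eq:onescale} over dyadic scales gives
\begin{equation}\label{eq:sum}
\|(\Pi_{D'}\varphi)_u\|_p\leq Cr^\xi\ .
\end{equation}
The choice $r=L$, $D'=\Lambda_{4L}$ proves the first claim, and with it the second claim when $|u-w|_\infty>L/2$.

If $0<|u-w|_\infty\leq L/2$, let $r$ be the smallest power of two with $r\geq2|u-w|_\infty$. Put $D_\ell=u+\Lambda_\ell$ for $\ell\leq L$ and $D_{2L}=\Lambda_{4L}$. Summing over powers of two,
\[
\varphi=\Pi_{D_r}\varphi+\sum_{r\leq\ell\leq L}(\Pi_{D_{2\ell}}-\Pi_{D_\ell})\varphi\ .
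\]
By \eqref{eq:sum}, the first term is at most $Cr^\xi$ in $L^p$ both at $u$ and at $w$. By \eqref{eq:onescale}, the increment of the sum between $u$ and $w$ is at most $Cr\sum_{\ell\geq r}\ell^{-d/4}\leq Cr^\xi$ in $L^p$.
\end{proof}

Let $B=[0,L)^d\cap\Z^d$. Call $u\in B$ {\it regular} for $\varphi$ if
\begin{equation}\label{eq:regular}
|\varphi_u|\leq M_0L^\zeta\qquad\text{and}\qquad|\varphi_{u+v}-\varphi_u|\leq M_0|v|^\zeta\quad\text{for all }v\in\Lambda_L\ .
\end{equation}

\begin{cor}\label{cor:regular}
There is $M_0$, independent of $L$, such that each $u\in B$ is regular with probability at least $3/4$.
\end{cor}

\begin{proof}
Take $\xi\in(\xi_0,\zeta)$ and $p>d/(\zeta-\xi)$. By Markov's inequality, \eqref{eq:regular} fails with probability at most $CM_0^{-p}\big(1+\sum_{v\neq0}|v|^{(\xi-\zeta)p}\big)$, and the sum is finite.
\end{proof}

From now on, $E_r$ is defined with $M=M_0+\sqrt n$.

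\section{The environment seen from a minimal surface}\label{sec:seen}

Let $u$ be uniform on $B$ and independent of $W$. Define $Q=Q_L$ as the law of
\[
T_{\lfloor\varphi_u\rfloor}\tau_uW\ .
\]
This environment is one of countably many images of $W$ under maps that preserve $\Pp$, so $Q\ll\Pp$. Let $X_r$ be the density of $Q$ on $\F_r$. Then $\E[X_r\mid\F_{r/2}]=X_{r/2}$. The aim of this section is to approximate $X_r$, uniformly in $L$, by a bounded function of the noise in a thin slab.

\subsection{An entropy inequality}

Write $\Ent(\nu\,|\,P)$ for relative entropy. Pinsker's inequality says that the total variation norm of $\nu-P$ is at most $\sqrt{2\Ent(\nu\,|\,P)}$. We will use the following form of Shearer's inequality in two places.

\begin{lem}\label{lem:shearer}
Let $P=\bigotimes_{i\in I}P_i$ be a finite product of probability measures on standard Borel spaces, and let $\Ent(\nu\,|\,P)<\infty$. For $S\subseteq I$, let $J(S)$ be the relative entropy of the marginals of $\nu$ and $P$ on $S$. Fix $I_0\subseteq I$, and let $S$ be a random subset of $I\setminus I_0$ that contains each point with probability at most $p$. Then the average of $J(I_0\cup S)-J(I_0)$ is at most $p\,J(I)$.
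\end{lem}

\begin{proof}
For $i\notin S'$, the difference $J(S'\cup\{i\})-J(S')$ is the mean relative entropy, with respect to $P_i$, of the conditional law of coordinate $i$ given the coordinates in $S'$. By convexity it is non-negative and non-decreasing in $S'$. Order $I\setminus I_0$, and let $\delta_i$ be this difference when $S'$ consists of $I_0$ and all predecessors of $i$. Then $J(I_0\cup S)-J(I_0)\leq\sum_{i\in S}\delta_i$, while $\sum_i\delta_i\leq J(I)$.
\end{proof}

\subsection{Locality of the density}

For a given $r$, put
\[
\rho=\lceil r^\zeta\rceil\qquad\text{and}\qquad V_r=(2\rho+1)^n\ .
\]

\begin{prop}\label{prop:local}
For $L\geq r^2$ there is a probability density $\widetilde X_r\leq V_r$, depending only on the noise in $\Lambda_r\times(-2\rho-2,2\rho+2)^n$, such that
\[
\|X_r-\widetilde X_r\|_1\leq Cr^{-c}\ .
\]
\end{prop}

The idea is to condition on a coarse description of the surface. This has a small entropy cost per window of size $r$. Once the description is known, the surface is determined by the noise near it.

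\begin{proof}
We may assume $r\geq2$. Choose $\xi>\xi_0$ and $\e\in(0,1)$ with $(1+\e)\xi<\zeta$. Let $R$ be the smallest power of two with $R\geq r^{1+\e}$, so that $R\leq L$.

\medskip\noindent{\it Step 1: the coarse description.}
Partition $B$ into cubes $\Delta$ of side $R$, called cells, and fix a corner $v_\Delta$ of each. Set
\[
z_\Delta=\lfloor\varphi_{v_\Delta}\rfloor\ ,\qquad t_\Delta=\Big\lceil\max_{v\in\Delta}|\varphi_v-z_\Delta|_\infty\Big\rceil\ ,\qquad\Gamma=(z_\Delta,t_\Delta)_\Delta\ .
\]
An integer vector of fixed dimension whose norm has mean at most $a\geq2$ has Shannon entropy at most $C\log a$. We can encode $\Gamma$ by the $t_\Delta$, one of the $z_\Delta$, and the differences of the $z_\Delta$ along a spanning tree of adjacent cells. Proposition~\ref{prop:rough} therefore gives
\begin{equation}\label{eq:entropy}
\sum_\gamma\Pp(\Gamma=\gamma)\log\frac1{\Pp(\Gamma=\gamma)}\leq C(L/R)^d\log R+C\log L\leq C(L/R)^d\log R\ .
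\end{equation}

Call the pair $(\Gamma,u)$ {\it good} if $u+\Lambda_r$ lies in a single cell $\Delta$ and $t_\Delta\leq\rho$. By Proposition~\ref{prop:rough} with $p$ large,
\begin{equation}\label{eq:good}
\Pp\big((\Gamma,u)\text{ is not good}\big)\leq Cr/R+CR^d(R^\xi/\rho)^p\leq Cr^{-c}\ .
\end{equation}

\medskip\noindent{\it Step 2: near and far noise.}
Fix a value $\gamma$ of $\Gamma$ with positive probability. Let $\nu$ be the law of $(W_v)_{v\in\Lambda_{4L}}$ given $\Gamma=\gamma$, so that $\Ent(\nu\,|\,\Pp)=\log(1/\Pp(\Gamma=\gamma))$.

We split each $W_v$ into a near part $N_v$ and a far part $F_v$. If $v$ lies in a cell with $t_\Delta\leq\rho$, then $N_v$ is the restriction of $W_v$ to $z_\Delta+(-\rho-2,\rho+2)^n$, and $F_v$ is its restriction to the complement. At all other sites $N_v=W_v$ and $F_v$ is trivial. The splitting is deterministic because $\gamma$ is fixed, so all these parts are independent under $\Pp$.

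On $\{\Gamma=\gamma\}$, the surface $\varphi$ satisfies $|\varphi_v-z_\Delta|_\infty\leq\rho$ throughout each cell with $t_\Delta\leq\rho$. It is thus the lexicographically first minimizer among surfaces obeying these constraints. The energy of such surfaces involves only $N=(N_v)_v$. Consequently,
\begin{equation}\label{eq:function}
\text{$\nu$-almost surely, $\varphi$ is a function of $N$.}
\end{equation}

Let $N(u)$ and $F(u)$ be the near and far parts at the sites of $u+\Lambda_r$. Let $\alpha(\gamma,u)$ be the relative entropy of the $\nu$-law of $N(u)$ with respect to its $\Pp$-law. Let $\beta(\gamma,u)$ be the $\nu$-mean relative entropy of the conditional $\nu$-law of $F(u)$ given all of $N$, with respect to the $\Pp$-law of $F(u)$. A given site belongs to $u+\Lambda_r$ with probability at most $|\Lambda_r|/L^d$. Apply Lemma~\ref{lem:shearer} to the law of $N$, and then to the conditional law of $(F_v)_v$ given $N$. By the chain rule,
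\[
\frac1{|B|}\sum_{u\in B}\big(\alpha(\gamma,u)+\beta(\gamma,u)\big)\leq\frac{|\Lambda_r|}{L^d}\,\Ent(\nu\,|\,\Pp)\ .
\]
Averaging over $\gamma$ and using \eqref{eq:entropy}, we obtain
\begin{equation}\label{eq:ab}
\E\big[\alpha(\Gamma,u)+\beta(\Gamma,u)\big]\leq C(r/R)^d\log R\leq Cr^{-c}\ .
\end{equation}

\medskip\noindent{\it Step 3: the approximate density.}
Fix a good pair $(\gamma,u)$, with cell $\Delta$. Put $Y=\lfloor\varphi_u\rfloor-z_\Delta$, an integer vector in $[-\rho,\rho]^n$. Let $\pi(N(u),\cdot)$ be the conditional law of $Y$ given $N(u)$ under $\nu$.

By \eqref{eq:function}, the pair $(N(u),Y)$ is a function of $N$. So by Pinsker's inequality, the $\nu$-law of $(N(u),Y,F(u))$ changes by at most $\sqrt{2\beta}$ in total variation norm if $F(u)$ is replaced by an independent copy with its $\Pp$-law. It changes by at most another $\sqrt{2\alpha}$ if we then draw $N(u)$ from $\Pp$ and $Y$ from $\pi(N(u),\cdot)$.

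After these two replacements, the restriction $W'$ of $T_{z_\Delta}\tau_uW$ to $\Lambda_r$ is white noise. We may regard $\pi$ as a function of the restriction of $W'$ to $\Lambda_r\times(-\rho-2,\rho+2)^n$. The environment seen from the surface is $T_YW'$. For bounded measurable $f$,
\[
\E f(T_YW')=\sum_y\E\big[\pi(W',y)f(T_yW')\big]=\E\Big[f(W')\sum_y\pi(T_{-y}W',y)\Big]\ ,
\]
where $y$ runs over $[-\rho,\rho]^n\cap\Z^n$. Hence $T_YW'$ has the density
\[
X^{\gamma,u}(W')=\sum_y\pi(T_{-y}W',y)\ .
\]
This is at most $V_r$ and depends only on the noise in $\Lambda_r\times(-2\rho-2,2\rho+2)^n$.

For pairs that are not good, put $X^{\gamma,u}=1$. Let $\widetilde X_r$ be the average of $X^{\gamma,u}$ over the law of $(\Gamma,u)$. Then
\[
\|X_r-\widetilde X_r\|_1\leq2\,\Pp\big((\Gamma,u)\text{ is not good}\big)+\E\big[\sqrt{2\alpha}+\sqrt{2\beta}\big]\ ,
\]
and the claim follows from \eqref{eq:good} and \eqref{eq:ab}.
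\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Preliminaries}

Let $K$ be as in Theorem~\ref{thm:hit}. By Frostman's lemma \cite[Chapter~8]{Mattila}, there are $\kappa\in(0,2n/3)$ and a probability measure $\mu$ on $K$ that gives mass at most $C\theta^{q-\kappa}$ to every ball of radius $\theta$.

\begin{lem}\label{lem:spread}
For $v\in\Z^d\setminus\{0\}$, $y\in\R^n$ and $t>0$,
\[
\mu\{h:|h(v)-y|_\infty\leq t\}\leq C\big(t/|v|^m\big)^{n-\kappa}\ .
\]
\end{lem}

\begin{proof}
Give $\Pol$ the Euclidean norm of its coefficients. The map $h\mapsto h(v)/|v|^m$ is then an orthogonal projection followed by an isometry onto $\R^n$. For $d\geq3$ this is clear, and for $d=2$ it follows from $(v_1^2-v_2^2)^2+(2v_1v_2)^2=|v|^4$. Put $\theta=t/|v|^m$, which we may assume is at most $1$. The set in question lies within $C\theta$ of an affine subspace of dimension $q-n$. Its intersection with $K$ is therefore covered by $C\theta^{-(q-n)}$ balls of radius $\theta$.
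\end{proof}

In every dimension $\xi_0\leq m/4$, and $n-\kappa>n/3$. Hence $n\xi_0<(m-\xi_0)(n-\kappa)$. After decreasing $\zeta$ if necessary, we can fix a number $a$ with
\begin{equation}\label{eq:a}
n\zeta<a<(m-\zeta)(n-\kappa)\ .
\end{equation}

For $h\in\Pol$, let $Q^h$ be the image of $Q$ under $T_{-h}$. Its density on $\F_r$ is $X_r^h=X_r\circ T_h$. The density of the averaged measure $\int Q^h\,\mu(dh)$ on $\F_r$ is
\[
\overline X_r=\int X_r^h\,\mu(dh)\ .
\]

\begin{lem}\label{lem:event}
If $r<L$, then $\E[\overline X_r\,;E_r]\geq3/4$.
\end{lem}

\begin{proof}
Fix $h\in K$. The surface $\psi_v=\varphi_{u+v}-\lfloor\varphi_u\rfloor$ is minimal in $\Lambda_r$ for $T_{\lfloor\varphi_u\rfloor}\tau_uW$. By Lemma~\ref{lem:cov}, $\chi=\psi+h$ is minimal in $\Lambda_r$ for the image of this environment under $T_{-h}$. If $u$ is regular, $\chi$ satisfies \eqref{eq:Er}. So $Q^h(E_r)\geq3/4$ by Corollary~\ref{cor:regular}. Now integrate over $h$.
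\end{proof}

\subsection{The averaged density converges}

\begin{prop}\label{prop:cauchy}
For $r\geq2$ and $L\geq r^2$,
\[
\|\overline X_r-\overline X_{r/2}\|_1\leq Cr^{-c}\ .
\]
\end{prop}

\begin{proof}
Put $Z^h=\widetilde X_r\circ T_h$. This is a probability density bounded by $V_r$, and it depends only on the noise in the tube
\[
U^h=\{(v,y):\ v\in\Lambda_r,\ |y-h(v)|_\infty<2\rho+2\}\ .
\]
Since $T_h$ preserves $\Pp$, Proposition~\ref{prop:local} gives $\|Z^h-X_r^h\|_1\leq Cr^{-c}$. Also $\E[X_r^h\mid\F_{r/2}]=X^h_{r/2}$. It therefore suffices to bound the $L^1$ norm of
\[
\int\big(Z^h-\E[Z^h\mid\F_{r/2}]\big)\,\mu(dh)\ .
\]

Let $k=\lceil r^a\rceil$ and let $h_1,\dots,h_k$ be independent samples from $\mu$. Write $Z_i=Z^{h_i}$ and $U_i=U^{h_i}$. By Jensen's inequality, the norm we want is at most the average over $h_1,\dots,h_k$ of
\begin{equation}\label{eq:sample}
\Big\|\frac1k\sum_{i=1}^k\big(Z_i-\E[Z_i\mid\F_{r/2}]\big)\Big\|_1\ .
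\end{equation}
Fix the samples. Let $\mathcal H_i$ be generated by $\F_{r/2}$ and the noise in $U_1\cup\dots\cup U_i$. We split the $i$-th summand as
\[
\big(Z_i-\E[Z_i\mid\mathcal H_{i-1}]\big)+\big(\E[Z_i\mid\mathcal H_{i-1}]-\E[Z_i\mid\F_{r/2}]\big)\ .
\]

The first terms are martingale differences, each with second moment at most $\E Z_i^2\leq V_r$. Their contribution to \eqref{eq:sample} is at most $\sqrt{V_r/k}$.

For the second terms, let $S_i$ be the set of sites where the $i$-th tube meets an earlier one outside the inner box:
\[
S_i=\big\{v\in\Lambda_r\setminus\Lambda_{r/2}:\ |h_i(v)-h_j(v)|_\infty\leq4\rho+4\text{ for some }j<i\big\}\ .
\]
The variable $Z_i$ depends only on the noise in $U_i$, and white noise is independent on disjoint sets. So in $\E[Z_i\mid\mathcal H_{i-1}]$ it is enough to condition on $\F_{r/2}$ and the noise in $U_i\cap\bigcup_{j<i}U_j$. All of this noise sits above sites of $\Lambda_{r/2}\cup S_i$. Let $J_i(S)$ be the relative entropy of the marginal of $Z_i\,d\Pp$ on $(W_v)_{v\in S}$. Conditional expectation contracts $L^1$, so Pinsker's inequality gives
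\begin{align*}
\big\|\E[Z_i\mid\mathcal H_{i-1}]-\E[Z_i\mid\F_{r/2}]\big\|_1
&\leq\big\|\E[Z_i\mid W_v,\,v\in\Lambda_{r/2}\cup S_i]-\E[Z_i\mid\F_{r/2}]\big\|_1\\
&\leq\Big(2\big(J_i(\Lambda_{r/2}\cup S_i)-J_i(\Lambda_{r/2})\big)\Big)^{1/2}\ .
\end{align*}

Now keep $h_i$ fixed and average over $h_1,\dots,h_{i-1}$. This leaves $J_i$ unchanged and makes $S_i$ random. By Lemma~\ref{lem:spread}, each site belongs to $S_i$ with probability at most
\[
p=Ck\,(\rho/r^m)^{n-\kappa}\ .
\]
Since $J_i(\Lambda_r)\leq\log V_r$, Lemma~\ref{lem:shearer} and Jensen's inequality bound the averaged norm by $\sqrt{2p\log V_r}$.

Altogether, the average of \eqref{eq:sample} is at most
\[
\sqrt{V_r/k}+\sqrt{2p\log V_r}\leq Cr^{(n\zeta-a)/2}+Cr^{(a-(m-\zeta)(n-\kappa))/2}\sqrt{\log r}\ .
\]
Both exponents are negative by \eqref{eq:a}.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
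Let $2\leq r_0\leq r$ and take $L=r^2$. The function $\int\widetilde X_{r_0}\circ T_h\,\mu(dh)$ is bounded by $V_{r_0}$. By Proposition~\ref{prop:local}, and Proposition~\ref{prop:cauchy} summed over the dyadic scales between $r_0$ and $r$, it is within $Cr_0^{-c}$ of $\overline X_r$ in $L^1$. The constants do not depend on $L$, so we can fix $r_0$ with $Cr_0^{-c}\leq1/4$. Lemma~\ref{lem:event} then gives
\[
\frac34\leq\E[\overline X_r\,;E_r]\leq V_{r_0}\Pp(E_r)+\frac14\ .
\]
Thus $\Pp(E_r)\geq1/(2V_{r_0})$ for all $r\geq r_0$, and Lemma~\ref{lem:zeroone} applies.
\end{proof}

Let $\Sl=\Sl(W)$ be the set of $h\in\Pol$ for which \eqref{eq:asym} holds with some $\varphi\in\G(W)$.

\begin{cor}\label{cor:dim}
Almost surely, $\dim_H(\Sl\cap O)\geq2n/3$ for every non-empty open set $O\subseteq\Pol$.
\end{cor}

\begin{proof}
By taking a countable base, it is enough to treat one set $O$. Let $s\in(q-2n/3,q)$. Choose a ball $O'$ and a compact set $K$ with $K+O'\subseteq O$, such that the Hausdorff and upper box dimensions of $K$ both equal $s$. A product of self-similar Cantor sets will do.

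Apply Theorem~\ref{thm:hit} to the sets $K+g$. By Fubini's theorem, almost surely $\Sl$ meets $K+g$ for Lebesgue-almost every $g\in O'$. Then the difference set $(\Sl\cap O)-K$ has positive measure. It is a Lipschitz image of $(\Sl\cap O)\times K$, so the product inequality for dimensions \cite[Chapter~8]{Mattila} gives
\[
q\leq\dim_H\big((\Sl\cap O)\times K\big)\leq\dim_H(\Sl\cap O)+s\ .
\]
Finally let $s$ decrease to $q-2n/3$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each integer $M'$, the set of $h$ admitting some $\varphi\in\G(W)$ with $|\varphi_v-h(v)|\leq M'(1+|v|)^\zeta$ for all $v$ is closed, by the compactness argument of Lemma~\ref{lem:zeroone}. So $\Sl$ is a countable union of closed sets. It is uncountable by Corollary~\ref{cor:dim}, and hence has the cardinality of the continuum. Since $\zeta<1$, distinct elements of $\Sl$ correspond to distinct surfaces. The set of all surfaces also has the cardinality of the continuum, which completes the proof.
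\end{proof}

\subsection{Linear growth for $d=2$ and $n=1$}

In codimension one, two surfaces with different slopes cross transversally, and we can count their intersections directly.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Identify linear maps with vectors $A\in\R^2$. Decrease $\zeta>1/2$ so that $\zeta/(1-\zeta)<\dim_HK$. By Frostman's lemma there is a probability measure $\mu$ on $K$ with
\begin{equation}\label{eq:energy}
\iint|A-A'|^{-\zeta/(1-\zeta)}\,\mu(dA)\,\mu(dA')<\infty\ .
\end{equation}

For $A\in K$ and $t\in[0,L]$, put $g(v)=A\cdot v+t$ and $\varphi^{A,t}=g+\varphi(T_gW)$. By Lemma~\ref{lem:cov}, this surface is minimal in $\Lambda_{4L}$ for $W$. Let $G^{A,t}\subseteq B$ be the set of regular sites of $\varphi(T_gW)$. For $u\in B$ and $y\in\Z$, define
\[
Z(u,y)=\int\mu(dA)\int_0^Ldt\ 1\{u\in G^{A,t},\ \lfloor\varphi^{A,t}_u\rfloor=y\}\ .
\]
Corollary~\ref{cor:regular} gives $\E\sum_{u,y}Z(u,y)\geq3L^3/4$. We claim that, deterministically,
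\begin{equation}\label{eq:second}
\sum_{u,y}Z(u,y)^2\leq CL^3\ .
\end{equation}

Take two pairs $(A,t)$ and $(A',t')$, and put $\theta=\max\{|A-A'|,L^{\zeta-1}\}$. Let $I$ be the set of $u\in G^{A,t}\cap G^{A',t'}$ with $|\varphi^{A,t}_u-\varphi^{A',t'}_u|\leq1$. By the first condition in \eqref{eq:regular}, $I$ is empty unless $|t-t'|\leq C\theta L$. By the second condition, any $u,w\in I$ satisfy
\[
|(A-A')\cdot(u-w)|\leq2+2M_0|u-w|^\zeta\ .
\]
Suppose that $\theta=|A-A'|$, and cover $B$ by $CL$ strips of unit width parallel to $A-A'$. If $u,w\in I$ lie in the same strip, the last display forces $|u-w|\leq C\theta^{-1/(1-\zeta)}$. Hence
\[
|I|\leq CL\,\theta^{-1/(1-\zeta)}\ .
\]
If instead $\theta=L^{\zeta-1}$, this bound holds because $|I|\leq L^2$. Integrating $|I|$ over $t$ and $t'$ gives at most $CL^3\theta^{-\zeta/(1-\zeta)}$. Then \eqref{eq:second} follows from \eqref{eq:energy}.

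By \eqref{eq:second} and the Cauchy-Schwarz inequality, the expected number of pairs $(u,y)$ with $Z(u,y)>0$ is at least $cL^3$. Every such pair has $|y|\leq CL$, so there are at most $CL^3$ candidates. If $Z(u,y)>0$ and $r<L$, then for some $(A,t)$ the surface $\chi_v=\varphi^{A,t}_{u+v}-y$ shows that $T_y\tau_uW\in E_r$. For each fixed $(u,y)$ this event has probability $\Pp(E_r)$. Therefore $\Pp(E_r)\geq c$ for every $r$, and Lemma~\ref{lem:zeroone} concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} L.-P. Arguin and M. Damron. On the number of ground states of the Edwards-Anderson spin glass model. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} 50 (2014). arXiv:1110.6913.

\bibitem{BGP} M. Bassan, S. Gilboa and R. Peled. Non-constant ground configurations in the disordered ferromagnet. arXiv:2309.06437.

\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer. Some intersection theorems for ordered sets and graphs. {\it J. Combin. Theory Ser. A} 43 (1986).

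\bibitem{Delmotte} T. Delmotte. In\'egalit\'e de Harnack elliptique sur les graphes. {\it Colloq. Math.} 72 (1997).

\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

\bibitem{DEP} B. Dembin, D. Elboim and R. Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.

\bibitem{Falconer} K. J. Falconer. Continuity properties of $k$-plane integrals and Besicovitch sets. {\it Math. Proc. Cambridge Philos. Soc.} 87 (1980).

\bibitem{GP} P. Galicza and G. Pete. Sparse reconstruction in spin systems I: iid spins. {\it Israel J. Math.} (2024).

\bibitem{Kahane} J.-P. Kahane. Positive martingales and random measures. {\it Chinese Ann. Math. Ser. B} 8 (1987).

\bibitem{Ledoux} M. Ledoux. {\it The Concentration of Measure Phenomenon.} American Mathematical Society, 2001.

\bibitem{Marstrand} J. M. Marstrand. Packing planes in $\R^3$. {\it Mathematika} 26 (1979).

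\bibitem{Mattila} P. Mattila. {\it Geometry of Sets and Measures in Euclidean Spaces.} Cambridge University Press, 1995.

\bibitem{Newman} C. M. Newman. {\it Topics in Disordered Systems.} Birkh\"auser, 1997.

\bibitem{OAI} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, 2026, github.com/openai/math.

\bibitem{Wehr} J. Wehr. On the number of infinite geodesics and ground states in disordered systems. {\it J. Stat. Phys.} 87 (1997).

\end{thebibliography}

\end{document}
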